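\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\on}{\operatorname}
\newcommand{\cA}{{\cal A}}\newcommand{\cB}{{\cal B}}\newcommand{\cC}{{\cal C}}
\newcommand{\cE}{{\cal E}}\newcommand{\cG}{{\cal G}}\newcommand{\cH}{{\cal H}}
\newcommand{\cK}{{\cal K}}\newcommand{\cL}{{\cal L}}\newcommand{\cO}{{\cal O}}
\newcommand{\cP}{{\cal P}}\newcommand{\cQ}{{\cal Q}}\newcommand{\cR}{{\cal R}}
\newcommand{\cT}{{\cal T}}\newcommand{\cW}{{\cal W}}\newcommand{\cX}{{\cal X}}
\newcommand{\cY}{{\cal Y}}\newcommand{\cZ}{{\cal Z}}
\newcommand{\A}{{\mathbb A}}\newcommand{\PP}{{\mathbb P}}\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\HH}{{\mathbb H}}\newcommand{\TT}{{\mathbb T}}
\newcommand{\Fq}{{\mathbb F}_q}\newcommand{\Qlb}{\bar{\mathbb Q}_\ell}
\newcommand{\Gm}{{\mathbb G}_m}\newcommand{\Ga}{{\mathbb G}_a}
\newcommand{\He}{{\mathsf H}}\renewcommand{\H}{\on{H}}
\newcommand{\RG}{\on{R\Gamma}}\newcommand{\Bun}{\on{Bun}}\newcommand{\Pic}{\on{Pic}}
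\newcommand{\Jac}{\on{Jac}}\newcommand{\Hom}{\on{Hom}}\newcommand{\End}{\on{End}}
\newcommand{\HOM}{{\cal H}om}\newcommand{\Ext}{\on{Ext}}\newcommand{\Sym}{\on{Sym}}
\newcommand{\SO}{\on{SO}}\newcommand{\GSp}{\on{GSp}}\newcommand{\Sp}{\on{Sp}}
\newcommand{\GL}{\on{GL}}\newcommand{\BP}{\on{BP}}\newcommand{\Wh}{\on{Wh}}
\newcommand{\Cl}{\on{Cl}}\newcommand{\IC}{\on{IC}}\newcommand{\ev}{\on{ev}}
\newcommand{\Res}{\on{Res}}\newcommand{\Fr}{\on{Fr}}\newcommand{\tr}{\on{tr}}
\renewcommand{\div}{\on{div}}\newcommand{\iso}{\,\widetilde\to\,}
\newcommand{\tw}[1]{\langle #1\rangle}
\newcommand{\Sect}[1]{\bigskip\medskip\centerline{\scshape #1}\nopagebreak}
\newcommand{\No}[1]{\par\medskip\noindent #1\ }
\newcommand{\Step}[1]{\par\smallskip\noindent{\bf Step #1}.}
\newtheorem{Lm}{Lemma}
\newtheorem{Th}{Theorem}
\newtheorem{Pp}{Proposition}

\begin{document}
\title{Bessel periods of automorphic sheaves\\ for $\GSp_4$ and odd orthogonal groups}
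\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Let $F$ be a cuspidal Hecke eigensheaf for $\SO_{2n+1}$ on a curve $X$ in characteristic $p>2n+1$, with irreducible eigenvalue $E$ and one-dimensional Whittaker coefficient. We determine its Bessel periods for all smooth connected double coverings $Y\to X$, ramified or not. The period attached to a character $J$ is the spinor module of $\H^1(Y,E\otimes J)$. (If the data do not come from a finite field, the monodromy of $J$ is assumed to have no $p$-torsion.) For $n=2$ this is the formula conjectured by Lysenko for $\GSp_4$.

Over a finite field we deduce a formula of B\"ocherer type in every rank: the squared ratio of the Bessel period to the Whittaker coefficient is the central $L$-value.
\end{abstract}

\Sect{1. Introduction}

\No{1.1} We begin with automorphic functions. A generic cusp form $f$ on $\SO_{2n+1}$ has Whittaker coefficients and Bessel periods. The former are determined by the first of them and the Hecke eigenvalues. The latter depend on a quadratic extension and a character $\chi$ of the corresponding torus $\SO_2$, and Hecke operators give no relation between different extensions. For $n=2$ they are the Fourier coefficients of a Siegel modular form, averaged over a class group.

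B\"ocherer's conjecture, in the general form given by Liu \cite{Liu}, expresses the squared Bessel period through $L(\frac12,f\times\chi)$. For tempered forms over number fields, Furusawa and Morimoto proved it for $n=2$ \cite{FM2}, and for $\chi=1$ under additional assumptions \cite{FM1}.

The geometric theory was started by Lysenko in \cite{L1}. He defined the Fourier coefficients of a sheaf on $\Bun_{\GSp_4}$ along the Siegel parabolic, found the relation imposed on them by the Hecke property, and indexed the generic ones by line bundles on double coverings. In \cite{L2} he conjectured that the tensor square of the Bessel period of an eigensheaf is the geometric $L$-function, and verified this for \'etale coverings and theta-lifts from $\on{GO}_4$. The analogous formula for $\GL_2$ is proved in \cite{L2,L3}. Our purpose is to prove it for cuspidal eigensheaves on all odd orthogonal groups, and to identify the period itself.

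\No{1.2} Let $n\ge 2$, and let $k$ be an algebraically closed field of characteristic $p>2n+1$. Let $X$ be a smooth projective connected curve of genus $g\ge2$ over $k$, with canonical bundle $\Omega$. We use $\Qlb$-sheaves with $\ell\ne p$, fix an Artin--Schreier sheaf $\cL_\psi$, and write $\tw{m}=[m](\frac m2)$. Set $G=\SO_{2n+1}$. A $G$-bundle is an oriented vector bundle $M$ of rank $2n+1$ with a nondegenerate quadratic form $Q$.

Let $\cC$ be a line bundle of degree $d$ on $X$ and $0\ne\delta\in\H^0(X,\cC^2)$. The square root of $\delta$ defines a double covering $\pi:Y=Y_\delta\to X$ with involution $\sigma$. Put $A_i=\Omega^{n-i}\otimes\cC^{-1}$. Let $\cZ_\delta$ be the stack classifying $M\in\Bun_G$ with subbundles and isomorphisms
$$
0=L_0\subset L_1\subset\dots\subset L_n\subset M,\qquad L_i/L_{i-1}\iso A_i,
$$
such that $Q|_{L_n}$ is the pull-back of the form $\delta$ on $A_n$. Let $\ev_i\in\Ext^1(A_{i+1},A_i)=k$ be the class of $L_{i+1}/L_{i-1}$, and $\ev=\ev_1+\dots+\ev_{n-1}$.

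The $\SO_3$-bundle $W=L_{n-1}^\perp/L_{n-1}$ comes with a nowhere vanishing map $w:\cC^{-1}\to W$ such that $Q(w)=\delta$. Such pairs $(W,w)$ form the stack
$$
\cP_\delta=\Pic Y/\Pic X,
$$
a line bundle $B$ corresponding to the traceless endomorphisms of $\pi_*B$. By a {\it character} we mean a rank one local system $J$ on $Y$ with trivialized norm. It defines a local system $AJ$ on $\cP_\delta$. The {\it Bessel period} of a complex $F$ on $\Bun_G$ is
\begin{equation}\label{BP}
\BP(F,J)=\RG_c(\cZ_\delta,\,F\otimes\cL_\psi(\ev)\otimes AJ)\tw{\dim\cZ_\delta}.
\end{equation}

Similarly, let $\cZ_{\Wh}$ classify $M$ with an isotropic flag $L_1\subset\dots\subset L_n$ and isomorphisms $L_i/L_{i-1}\iso\Omega^{n+1-i}$. Since $L_n^\perp/L_n=\cO$, there are now $n$ extension classes. Let $\ev$ be their sum, and set
$$
\Wh(F)=\RG_c(\cZ_{\Wh},F\otimes\cL_\psi(\ev))\tw{\dim\cZ_{\Wh}}.
$$

Let $E$ be an irreducible $\Sp_{2n}$-local system on $X$, that is, a symplectic local system of rank $2n$ without nonzero isotropic subsystems. A {\it normalized eigensheaf} is a bounded constructible cuspidal complex $F$ on $\Bun_G$, which is a Hecke eigensheaf for $E$, and for which $\Wh(F)$ is a line placed in degree zero. For the existence of eigensheaves see \cite{GR,O}, and \cite{L4} for $n=2$. We take $F$ as given and do not use the geometric Langlands equivalence.

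If $Y$ is smooth and connected, the space
$$
\HH_J=\H^1(Y,\pi^*E\otimes J)(\tfrac12)
$$
has dimension $4n(2g-2+d)$. It carries the nondegenerate symmetric form $(\alpha,\beta)=\int_Y\alpha\cup\sigma^*\beta$. Write $\Cl(\HH_J)$ for its Clifford algebra.

\begin{Th}\label{T1}
Let $F$ be a normalized eigensheaf, $Y$ smooth and connected, and $J$ a character. Assume that either

{\rm a)} $X$, $Y$ and $F$ come from a finite field, or

{\rm b)} the monodromy group of $J$ has no element of order $p$.

\noindent
Then $\BP(F,J)$ is placed in degree zero, and Hecke correspondences induce an isomorphism of $\ZZ/2\ZZ$-graded algebras
$$
\Cl(\HH_J)\iso\End\BP(F,J).
$$
In particular, $\dim\BP(F,J)=2^{2n(2g-2+d)}$ and
\begin{equation}\label{square}
\BP(F,J)\otimes\BP(F,J)^*\iso\bigoplus_{m\ge0}\RG\big(Y^{(m)},(\pi^*E\otimes J)^{(m)}\big)\tw m .
\end{equation}
\end{Th}

The grading comes from the two components of $\cP_\delta$. The spinor module is self-dual up to a line, so (\ref{square}) also computes the tensor square of the period. For $n=2$ we have $G=\on{PGSp}_4$, and $L_1$ is a reduction to the Siegel parabolic. Rank one local systems on $X$ have square roots, so an eigensheaf for $\GSp_4$ descends to $\Bun_G$ after a twist. Thus we obtain the formula predicted in \cite{L2} for normalized eigensheaves on $\GSp_4$.

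\No{1.3} Suppose that all the data, including the Hecke property, are defined over $\Fq$. Fix $\Qlb\iso\mathbb C$, and assume $F$ mixed and $J$ of finite order. Let $f$ and $\chi_J$ be the trace functions of $F$ and $AJ$, and write $\psi$ for that of $\cL_\psi$. Set
$$
\on{B}(f,J)=q^{-\frac12\dim\cZ_\delta}\sum_{z\in\cZ_\delta(\Fq)}\frac{f(z)\,\psi(\ev z)\,\chi_J(z)}{|\on{Aut}z|}.
$$
Define $\on{W}(f)$ by the same sum over $\cZ_{\Wh}$, without $\chi_J$.

\begin{Th}\label{T2}
For a normalized eigensheaf $F$ and all $Y$, $J$ as above,
$$
|\on{B}(f,J)|^2=\det(1+\Fr,\HH_J)\,|\on{W}(f)|^2 .
$$
\end{Th}

The Hecke functor involves an odd shift, so the Satake parameters of $f$ are those of $E$ twisted by $(-1)^{\deg}$. The determinant is therefore $L(\frac12,f\times\chi_J)$. This is a B\"ocherer formula for everywhere unramified forms, with the Whittaker coefficient in place of the Petersson norm. In particular, the Bessel period vanishes if and only if the central value does.

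\No{1.4} That periods of this kind should be spinor modules is a prediction of Ben-Zvi, Sakellaridis and Venkatesh (\cite{BZSV}, Sect.~12.8). Liu and Wang \cite{LW} construct Clifford actions on periods from the local Plancherel algebra. Chen and Wang \cite{CW} prove the prediction for the split pair $\SO_m\times\SO_{m-1}$ in the de Rham setting, over the neutral component of the irreducible locus, computing the dimension by means of opers. Here the corank is $2n-1$, the torus is nonsplit and may ramify, and the characteristic is positive.

Our way to find the dimension is to move the covering. We let the branch points collide in pairs, until $Y$ becomes two copies of $X$ glued at $d$ points. For a general $J$ the limit character is ramified at every node. We show that the period then has no vanishing cycles (Sect.~4). On the split curve it unfolds to the Whittaker coefficient (Sect.~5). In Sect.~3 we construct the Clifford action and show that the dimension does not change when $J$ is deformed. The theorems are deduced in Sect.~6.

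Several ingredients are borrowed. For $n=2$ our Clifford multiplication is essentially one of the arrows in the Hecke triangles of (\cite{L1}, Sect.~7.6), and the local Bessel category is studied in \cite{L5}. Proposition~\ref{Pconst} adapts the Atiyah class argument of \cite{CW}. The use of nearby cycles on $\Bun_G$ rests on \cite{A2} and is inspired by \cite{GR}. Local acyclicity over the moduli of smooth coverings appears for $\GL_2$ in \cite{L2}. Sect.~5 is a geometric form of the root exchange in the Rankin--Selberg integral for $\SO_{2n+1}\times\GL_1$ (cf.~\cite{Gi}).

\Sect{2. Bessel stacks}

\No{2.1} {\scshape Notation}\ \ Obvious pull-backs are omitted. For $y\in X$ write $\cO_y\subset\cK_y$ for the completed local ring and its fraction field, and $t$ for a local parameter. From now on $F$ is a normalized eigensheaf. It vanishes outside a quasi-compact open substack, since its stalks at very unstable bundles are stalks of its constant terms. The bound on $p$ serves only to apply \cite{A1,A2}.

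Let $Y$ be smooth and connected. The local system $E$ is a sum of irreducible symplectic ones. A nonzero map from one of them to $\pi_*J$ would be generically an isomorphism. This is impossible, because $\det\pi_*J$ is the nontrivial quadratic character. By duality, $\RG(Y,E\otimes J)$ is placed in degree one, which gives the dimension of $\HH_J$ stated in 1.2.

\No{2.2} {\scshape Drinfeld compactification}\ \ Here $\delta$ may be zero. As in \cite{BG,FGV}, let $\bar\cZ_\delta$ classify $M\in\Bun_G$ with nonzero maps
$$
s_i:A_1\otimes\dots\otimes A_i\to\wedge^iM\qquad(1\le i\le n),
$$
which come from a flag as in 1.2 at the generic point of $X$. The saturated flag satisfies $\bar L_i/\bar L_{i-1}=A_i(D_i)$ for divisors $D_i$ with
\begin{equation}\label{ineq}
D_1+\dots+D_i=\div s_i,\qquad 2D_n\le\div\delta\quad(\text{if }\delta\neq0).
\end{equation}
Call a point {\it relevant} if $D_1\le\dots\le D_n$.

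Suppose that no $s_i$ vanishes at $y$. Over $\cO_y$ let $U$ be the unipotent radical of the stabilizer of $L_1\subset\dots\subset L_{n-1}$. It fixes all the $s_i$. Regluing $M$ by elements of $U(\cK_y)$ defines a groupoid, as in (\cite{L1}, 2.6--2.9). It changes $\ev_i$ by the character $\chi_i$, the residue of the component in $\HOM(A_{i+1},A_i)=\Omega$. A complex is {\it $U$-equivariant} if it changes by $\cL_\psi(\sum\chi_i)$ for all $y$.

\begin{Lm}\label{Lrel}
{\rm i)} A $U$-equivariant complex has zero stalks at irrelevant points.

{\rm ii)} On a relevant stratum with fixed $D_i$ it is the product of $\cL_\psi(\ev)$ and a complex coming from $\cP_{\delta'}$, where $\delta'$ is $\delta$ viewed as a section of $\cC(-D_n)^2$.
\end{Lm}
\begin{proof}
This is the argument of (\cite{FGV}, Sect.~6.2). Take $y$ outside the $D_i$. The flag splits over $X-y$, so the stabilizer of the point in $U(\cK_y)$ maps onto $\oplus_i\H^0(X-y,\Omega(D_i-D_{i+1}))$. The residue at $y$ vanishes on the $i$-th summand only if $D_i\le D_{i+1}$. This gives i). The fibres of the map to $\cP_{\delta'}$ are stacks of torsors under a unipotent group scheme, and $U(\cK_y)$ acts on them transitively. This gives ii).
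\end{proof}

Let $\cW$ be the extension by zero of $\cL_\psi(\ev)\tw{\dim\cZ_\delta}$ from $\cZ_\delta$. If $\div\delta$ is reduced then, by (\ref{ineq}), all relevant points lie in $\cZ_\delta$. In this case $\cW$ is clean, that is, it is also the $*$-extension.

\Sect{3. Hecke functors and the Clifford relation}

\No{3.1} In this section $Y$ is smooth and connected, and we drop the index $\delta$. Let $\cX_m$ be the ind-stack classifying $(x_1,\dots,x_m)\in X^m$, a point $b=(W_b,w_b)\in\cP$, a bundle $M\in\Bun_G$, and maps
$$
s_1,\dots,s_{n-1},\qquad \tilde s:A_1\otimes\dots\otimes A_{n-1}\otimes W_b\to\wedge^nM
$$
with poles allowed at the $x_j$. Generically they must come from an isotropic flag and an isomorphism of $\SO_3$-bundles $W_b\iso L_{n-1}^\perp/L_{n-1}$. With $s_n=\tilde s(w_b)$, Lemma~\ref{Lrel}~i) holds on $\cX_m$. The locally closed substack $X^m\times\cZ$ has no other relevant point in its closure. We again write $\cW$ for the clean extension of $\cL_\psi(\ev)\tw{\dim\cZ}$ from it.

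An isotropic line $\lambda\subset M_x$ determines a modification $M'$ of $M$, such that $M\cap M'$ consists of the sections orthogonal to $\lambda$ at $x$. The inverse modification is given by a line $\lambda'\subset M'_x$. Computing $M'/(M\cap M')$ in two ways, one gets
\begin{equation}\label{lines}
\lambda\otimes\lambda'\iso\Omega_x .
\end{equation}
This correspondence at $x_j$, with the shift $\tw{2n-1}$, is the Hecke functor $\He_j$ for the standard representation $V$ of $\Sp_{2n}$. It is self-adjoint and commutes with Verdier duality.

On $\cY_m=Y^m\times_{X^m}\cX_m$ let $T_j$ be the direct image under the automorphism $b\mapsto b+y_j$. It commutes with Hecke functors. Its inverse is the translation by $\sigma y_j$.

Given $K$ on $\cY_m$, let $\Pi(K)$ be the $!$-direct image of $F\otimes AJ(b)\otimes K$ to $Y^m$, and similarly for $\cX_m$. Put $P=\BP(F,J)=P^0\oplus P^1$. Then
\begin{equation}\label{Pi}
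\Pi(\cW)=P,\qquad\Pi(\He_jK)=E_{x_j}\otimes\Pi(K),\qquad\Pi(T_jK)=J_{y_j}\otimes\Pi(K).
\end{equation}

\begin{Pp}\label{PHecke}
{\rm i)} On $\cX_1$ there are natural morphisms
$$
\pi_*T\cW\tw{-1}\stackrel{u}{\to}\He\cW\stackrel{v}{\to}\pi_*T\cW\tw1 .
$$
Their composition is multiplication by the class
$$
\zeta=c_1(B\otimes\sigma^*B^{-1}\otimes\pi^*\Omega^{-n})\in\H^2(Y\times\cZ)(1),
$$
where $B$ represents the image in $\cP$ of the point of $\cZ$.

{\rm ii)} For fixed $x$ the complex $\He_x\cW$ is perverse, and irreducible over each component of $\cP$. For distinct $x_j$ the complex $\He_{x_1}\cdots\He_{x_m}\cW$ is perverse.
\end{Pp}
\begin{proof}
Let $\cH$ classify $x\in X$, $z\in\cZ$ and an isotropic line $\lambda\subset M_x$. Then $\He\cW$ is the $!$-direct image of $\cL_\psi(\ev z)\tw{\dim\cZ+2n-1}$ under the map replacing $M$ by $M'$. There are three cases.

1) $\lambda$ is not orthogonal to $L_1$. For $M'$ we get $(D_i)=(-x,0,\dots,0)$ and $W=W_b$. One recovers $M$ from $\lambda'=\bar L_{1,x}$. So this open piece maps bijectively onto a stratum, whose dimension for fixed $x$ is $\dim\cZ+2n-1$.

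2) Either $\lambda$ is orthogonal to $L_{i-1}$ but not to $L_i$, with $2\le i\le n$, or $\lambda$ lies in $L_i$ but not in $L_{i-1}$, with $i\le n-1$. Then $D_i=-x$ (resp., $D_i=x$), and the other $D_j$ vanish. These points are irrelevant and do not contribute.

3) $\lambda$ is orthogonal to $L_n$ and not contained in $L_{n-1}$. Its image in $W_x$ is an isotropic line orthogonal to $w$. Such lines correspond to the points $y\in Y$ over $x$. They form the line bundle $\sigma^*B\otimes B^{-1}\otimes\cC^{-1}$ on $Y$, since the kernel of $\pi^*\pi_*B\to B$ is $\sigma^*B\otimes\cC^{-1}$. As $\div\delta$ is reduced, $L_n$ remains a subbundle of $M'$. We get a point $z'\in\cZ$ with the same value of $\ev$ and with $B'=B(-y)$. The line $\lambda'$ is of the same type and lies over $\sigma y$. So this piece is an $\A^{n-1}$-bundle over $Y\times\cZ\ni(y,z')$, and it contributes $\pi_*T\cW\tw1$.

The pieces 2) and 3) form a divisor in $\cH$, the zero locus of a section of $\lambda^{-1}\otimes A_1^{-1}$. Let $v$ be the restriction to this divisor and $u$ its Gysin map. Then $vu$ is the Chern class of this line bundle. By (\ref{lines}), on piece 3) the line bundle is
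$$
\lambda'\otimes\Omega^{-n}\otimes\cC=B'\otimes\sigma^*B'^{-1}\otimes\Omega^{-n}.
$$
This proves i).

For fixed $x$ we have found a rank one local system in perverse degree $0$ on the stratum 1), and a complex in perverse degree $-1$ on its boundary. Since $\cW$ is clean, the same holds for the Verdier dual. So $\He_x\cW$ is the intermediate extension. At distinct points the calculations are independent, whence ii).
\end{proof}

\No{3.2} By adjunction $v$ is a morphism $\He\cW\to T\cW\tw1$ on $\cY_1$. By (\ref{Pi}) and 2.1, we may write
$$
\Pi(v)=\sum\alpha_i\otimes\gamma_i\in\HH_J\otimes\End^0(P).
$$
Using the form on $\HH_J$, view it as a map $\gamma:\HH_J\to\End^0(P)$. The operators $\gamma(\alpha)$ exchange $P^0$ and $P^1$.

\begin{Pp}\label{PCliff}
Assume $\BP(F,\Qlb)\ne0$. There is $c\in\Qlb^*$ such that for every $J$
$$
\gamma(\alpha)\gamma(\beta)+\gamma(\beta)\gamma(\alpha)=c\,(\alpha,\beta).
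$$
\end{Pp}
\begin{proof}
\Step1 Work over one component $\epsilon$ of $\cP$. On $\cY_2$ consider
$$
\phi=v_1v_2-v_2v_1:\ \He_1\He_2\cW\to T_1T_2\cW\tw2 .
$$
Let $\cE$ be the $*$-restriction of $\He_1\He_2\cW$ to the copy of $Y^2\times\cZ$ carrying $T_1T_2\cW$, divided by $\cW$. By cleanness, $\phi$ is a morphism $\cE\to\Qlb\tw2$.

Write $Y\times_XY=\Delta\cup\Delta^\sigma$, where $\Delta$ is the diagonal and $\Delta^\sigma$ the graph of $\sigma$. Outside this curve both compositions are given by integration over the same $\A^{2n-2}$-bundle, so $\phi$ vanishes there. No sign occurs, because the commutativity constraint of the Satake category is the geometric symmetry of the unshifted constant sheaves. Hence $\phi$ comes from a morphism $i^*\cE\to i^!\Qlb\tw2$, where $i$ is the inclusion of $(Y\times_XY)\times\cZ$. The target is placed in degrees $\ge0$, and its zeroth cohomology is $(\Qlb)_\Delta\oplus(\Qlb)_{\Delta^\sigma}$.

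\Step2 Fix $y_1,y_2$ over $x$. The stalk of $\cE$ at $(y_1,y_2,z)$ depends only on the restriction of $z$ to $\cO_x$. All these restrictions are isomorphic. Their automorphism group is an extension of $(\pi_*\cO_Y\otimes\cO_x)^*/\cO_x^*$ by $U(\cO_x)$, so it is connected. Thus $\cE_{y_1,y_2}$ has constant cohomology sheaves along $\cZ$. Further,
$$
\Hom(\cE_{y_1,y_2},\Qlb[-j])=\Hom(\He_x\cW,\,T_1T_2\He_x\cW[-j]).
$$
By Proposition~\ref{PHecke}~ii) this vanishes for $j>0$. For $j=0$ it vanishes unless $y_2=\sigma y_1$, since otherwise the two irreducible sheaves have different supports. For $y_2=\sigma y_1$ it is spanned by the identity, which corresponds to the symplectic form $V\otimes V\to\Qlb$.

So $i^*\cE$ is placed in degrees $\le0$, and the symplectic form identifies its zeroth cohomology with $(\Qlb)_{\Delta^\sigma}$. It follows that $\phi$ is a scalar multiple of the following composition: restrict to $\Delta^\sigma$, apply the symplectic form, apply the Gysin map of $\Delta^\sigma$. The scalar does not depend on $F$ or $J$.

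\Step3 Apply $\Pi$. The transposition of $Y^2$ sends $\alpha_i\boxtimes\alpha_j$ to $-\alpha_j\boxtimes\alpha_i$. Therefore
$$
\Pi(\phi)=\pm\sum(\alpha_i\boxtimes\alpha_j)\otimes(\gamma_i\gamma_j+\gamma_j\gamma_i).
$$
The class of $\Delta^\sigma$ in $\HH_J\otimes\HH_J$ is the tensor dual to our form. We obtain the required relation on $P^\epsilon$, with a constant $c_\epsilon$ independent of $J$.

Now take $J=\Qlb$. Compose $\Pi(vu)$ with the natural maps $\Qlb\to\pi_*\Qlb$ and $\pi_*\Qlb\to\Qlb$, and take the component in $\H^2(X)\otimes\End^0(P)$. By Proposition~\ref{PHecke} it is the degree of $\zeta$ on $Y$, namely the nonzero scalar $-2n(2g-2)$. On the other hand, it has the form $\sum\gamma_iu_i$ with $u_i\in\End^0(P)$. So $\sum\gamma_iP=P\ne0$.

If $c_0\ne c_1$, computing $\gamma(\alpha)^3$ in two ways gives $\gamma(\alpha)=0$ for all anisotropic $\alpha$, so $\gamma=0$. If $c_0=c_1=0$, the $\gamma_i$ generate a nilpotent algebra. Both cases contradict $\sum\gamma_iP=P$.
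\end{proof}

\No{3.3} For a rank one local system $\chi$ on $Y$ set $J_\chi=J\otimes\chi\otimes\sigma^*\chi^{-1}$. Let $\rho:\cZ\to\Jac Y$ be given by $B\otimes\sigma^*B^{-1}$, and let $\cB_J$ be the $!$-direct image under $\rho$ of the integrand of (\ref{BP}). This is a bounded constructible complex, and
\begin{equation}\label{Jac}
\BP(F,J_\chi)=\RG(\Jac Y,\cB_J\otimes A\chi).
\end{equation}

\begin{Pp}\label{Pconst}
The numbers $\dim\H^i\BP(F,J_\chi)$ are constant as $\chi$ runs through the continuous characters of $\H_1(Y,\ZZ_\ell)$.
\end{Pp}
\begin{proof}
The complexes (\ref{Jac}) are the closed fibres of the Mellin transform, a perfect complex over the noetherian domain $\ZZ_\ell[[\H_1(Y,\ZZ_\ell)]]\otimes\Qlb$ (\cite{EK}, Sect.~4). We show that its cohomology is locally free. Let $(R,\mathfrak m)$ be a completed local ring at a closed point, and $\mathsf d$ the differential of a minimal free model over $R$. We must prove $\mathsf d=0$.

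Take the universal character with coefficients in $\Lambda=R/\mathfrak m^r$, and let $P_\Lambda$ be the period. Let $Y^\circ\subset Y$ be a $\sigma$-stable affine open subset on which $\pi$ is \'etale. By adjunction, $u$ and $v$ give morphisms on $Y$
$$
J_\Lambda\otimes P_\Lambda\tw{-1}\to E\otimes P_\Lambda\to J_\Lambda\otimes P_\Lambda\tw1,
$$
whose composition over $Y^\circ$ is $\zeta$. By 2.1, $\RG(Y,E\otimes J_\Lambda^{\pm1})$ is a free module placed in degree one. So each morphism is a sum of products of a class in $\H^1$ on $Y$ and an endomorphism of $P_\Lambda$. Since $\H^2(Y^\circ,\Lambda)=0$, the class $\zeta$ acts by zero over $Y^\circ$.

The component of $\zeta$ in $\H^1(Y)\otimes\H^1(\cZ)$ is the pull-back of the Poincar\'e class, and $\H^1(Y)$ injects into $\H^1(Y^\circ)$. So every $\xi\in\H^1(\Jac Y)$ acts by zero in $\Ext^1_\Lambda(P_\Lambda,P_\Lambda)$. This action is the connecting map for the first order deformation of $\chi$ in the direction $\xi$. It is thus represented by $\partial_\xi\mathsf d$, where $\partial_\xi$ is the corresponding invariant derivation of $R$. Hence $\partial_\xi\mathsf d\equiv\mathsf dh-h\mathsf d$ modulo $\mathfrak m^r$ for some matrix $h$.

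If $\mathsf d$ vanished to a finite order $e\ge1$, some $\partial_\xi\mathsf d$ would vanish to order exactly $e-1$. For $r>e$ this is a contradiction.
\end{proof}

\Sect{4. Degeneration of the covering}

\No{4.1} Let $S$ be a smooth curve, $s\in S$, and $\bar\eta$ a geometric generic point of the henselization at $s$. Write $\Psi$ for nearby cycles. Consider a family $(\cC,\delta)$ over $S$ such that $\div\delta$ is reduced outside $s$, and $\delta_s\ne0$ has zeros of order at most two. So $Y_s$ is nodal, possibly reducible. The stacks $\cP$ and $\cZ$ are smooth over $S$. Let $Y^{sm}\subset Y$ be the complement of the nodes of $Y_s$.

Let $J$ be a character on $Y_{\bar\eta}$ of finite order prime to $p$. By Abhyankar's lemma and purity, after a finite base change and shrinking $S$, the local systems $J$ and $AJ$ extend to $Y^{sm}$ and $\cP$. The relation $AJ(b+y)=J_y\otimes AJ(b)$ persists. Note that $J$ may be ramified at the nodes of $Y_s$. Formula (\ref{BP}) defines periods $\BP_s$ and $\BP_{\bar\eta}$. On $\bar\cZ_s$ we have the perverse sheaf
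$$
\Psi_J=\Psi(\cW\otimes AJ).
$$

\begin{Pp}\label{Pnear}
We have $\RG_c(\bar\cZ_s,F\otimes\Psi_J)\iso\BP_{\bar\eta}$.
\end{Pp}
\begin{proof}
\Step1 Hecke eigensheaves have nilpotent singular support (\cite{A1}, Sect.~14.4). We use the following result of (\cite{A2}, Sect.~3--4). For $F$ with nilpotent singular support, the functor $K\mapsto(\on{pr}_S)_!(F\otimes K)$ on sheaves on $\Bun_G\times S$ is also defined by a kernel, namely by the preimage of $F$ under the miraculous functor. In particular, it commutes with $*$-direct images in the variable $S$. Apply this to the inclusion of $S-s$ and to all twists of $K$ by local systems near $s$. We get
\begin{equation}\label{amb}
\RG_c(\Bun_G,F\otimes\Psi K)\iso\RG_c(\Bun_G\times\bar\eta,F\otimes K).
\end{equation}
The map $\bar\cZ\to\Bun_G\times S$ is not proper. We will compactify it and show that the boundary does not contribute.

\Step2 Let $\cT\to S\times\A^1$ be the stack whose fibre over $a_n\in\A^1$ is $\bar\cZ_{a_n^2\delta}$. The torus $\TT=\Gm^n$ acts on it by rescaling the $A_i$, hence the $s_i$ and $a_n$. The map $\cT/\TT\to\Bun_G\times S$ is proper. Indeed, over a discrete valuation ring we can rescale the $s_i$ to be nonzero on the special fibre. At the generic point of that fibre they define a flag, and $\delta$ is a unit. So $a_n^2=Q(w)/\delta$ is integral.

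Let $\TT$ act on $(\PP^1)^{n-1}$, with coordinates $a_1,\dots,a_{n-1}$, so that $\sum_{i<n}a_i\ev_i$ is invariant. Then
$$
\bar\cT=(\cT\times(\PP^1)^{n-1})/\TT
$$
is proper over $\Bun_G\times S$. The weights of $a_1,\dots,a_n$ form a basis of the character lattice. So the open part where all $a_i\in\Gm$ is $\bar\cZ$.

Let $K$ be the extension by zero of $\cW\otimes AJ$ to $\bar\cT$. Up to a shift, on $\cT\times(\PP^1)^{n-1}$ it is the extension by zero of $\cL_\psi(\sum a_i\ev_i)\otimes AJ(W,w/a_n)$. By (\ref{amb}) and proper base change, it suffices to show that $F\otimes\Psi K$ has no compactly supported cohomology on $\bar\cT_s-\bar\cZ_s$.

\Step3 Where the $a_i$ are finite, $K$ has two equivariance properties. First, it changes by $\cL_\psi(\sum a_i\chi_i)$ under $U(\cK_y)$.

Second, let $D$ be an effective Cartier divisor of degree $m$ on $Y_{a_n^2\delta}$, whose image in $X$ avoids the zeros of the $s_i$ and the multiple zeros of $\delta$. Such divisors form a smooth scheme over $S\times\A^1$, including at $a_n=0$. Near $D$ the pair $(W,w)$ is given by a line bundle $B$ on $Y_{a_n^2\delta}$, and we replace $B$ by $B(D)$. After choosing a splitting
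$$
M=A_1\oplus\dots\oplus A_{n-1}\oplus W\oplus A_{n-1}^{-1}\oplus\dots\oplus A_1^{-1}
$$
on the formal neighbourhood of the image of $D$, we obtain a modification of $M$. It is invertible and does not change $L_n$. The splittings form a torsor under a pro-unipotent group, so both projections of this correspondence are pro-smooth. The sheaf $K$ changes by the fibre of $J^{(m)}$ at the pull-back of $D$ under $Y_\delta\to Y_{a_n^2\delta}$. This factor is a local system for all values of $a_n$, also over $s$.

Nearby cycles commute with smooth pull-backs and with twists by local systems. So $\Psi K$ has both properties.

\Step4 We claim that $\Psi K=0$ where $a_i=\infty$. Locally, after trivializing the data over $\cO_y$, choose a root subgroup $\Ga\subset U(\cK_y)$ with coordinate $\tau$, on which $\chi_i=\tau$ and the other $\chi_j$ vanish. The pull-back of $K$ under the action map is $K\otimes\cL_\psi(a_i\tau)$. Up to a shift, this is the Fourier transform of the direct image of $K$ along the graph of $a_i$ with values in $\A^1$. That graph is closed and has no point over $a_i=\infty$. The Fourier transform commutes with $\Psi$, because its $!$- and $*$-versions agree. The claim follows.

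\Step5 Stratify the rest of the boundary by the least $i\le n$ with $a_i=0$ and by the degrees of the $\div s_j$. On such a stratum $\bar L_i$ is isotropic, also when $i=n$. It defines a reduction to a maximal parabolic $P_i$, with Levi quotient $M_i$ and unipotent radical $U_i$. All remaining data refer only to the $M_i$-bundle. So the stratum is a base change of $\Bun_{P_i}\to\Bun_{M_i}$, and $U_i(\cK_y)$ acts transitively on the fibres of this map.

If $i<n$ then $U_i\subset U$, and $\chi_j$ vanishes on $U_i$ for $j\ne i$. Since $a_i=0$, the complex $\Psi K$ is $U_i(\cK_y)$-invariant.

If $i=n$, all the $\chi_j$ vanish on $U_n\cap U$. The quotient $U_n/(U_n\cap U)$ is the unipotent subgroup of $\SO(W)$ generated by the nilpotent element $w$. Consider the divisors $t^r+\beta w=0$, with $\beta\in\cO_y/t^r$, on the nonreduced curve $Y_0$. They act on $W$ through the elements $1+t^{-r}\beta w$, and so exhaust the loops into this subgroup modulo the regular ones. Their pull-back to $Y_\delta$ is $r\pi^*y$, which does not depend on $\beta$. So $\Psi K$ is again $U_n(\cK_y)$-invariant.

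In both cases the cohomology sheaves of $\Psi K$ are constant along the fibres of $\Bun_{P_i}\to\Bun_{M_i}$. Since $F$ is cuspidal, the stratum contributes zero.
\end{proof}

\No{4.2} Call a complex on $\bar\cZ_s$ {\it equivariant} if it has the two properties of Step~3, with all $a_i=1$.

\begin{Pp}\label{Pclean}
If $J$ is ramified at every node of $Y_s$, in particular if $Y_s$ is smooth, then $\BP_s\iso\BP_{\bar\eta}$.
\end{Pp}
\begin{proof}
Restrict an equivariant complex to a relevant stratum. By Lemma~\ref{Lrel} we get a complex $K'$ on $\cP_{\delta'}$, with $K'(b+y)=J_y\otimes K'(b)$ for $y\in Y_s^{sm}$. These translations generate the group, so $K'$ has lisse cohomology sheaves.

Outside $\cZ_s$, a relevant stratum has $D_n>0$, and $D_n$ is supported at the images of the nodes. The map $y\mapsto b+y$ extends to the points of $Y_{\delta'}$ over $D_n$, since these points are smooth. So $J\otimes K'(b)$ is unramified there, which forces $K'=0$.

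Thus $\Psi_J$ is the extension by zero from $\cZ_s$. On $\cZ_s$ it equals $\cW\otimes AJ$, because $\cZ\to S$ is smooth. Now apply Proposition~\ref{Pnear}.
\end{proof}

\Sect{5. The split covering}

\No{5.1} Let $\Sigma$ be a reduced divisor of degree $d\ge2$ on $X$. Take $\cC=\cO(\Sigma)$, and let $\delta$ be the square of its canonical section. Then $Y$ consists of two copies of $X$ glued along $\Sigma$. Let $J$ arise as in 4.1. Assume that its restriction $J'$ to the first copy of $X-\Sigma$ is ramified at every point of $\Sigma$.

\begin{Pp}\label{Psplit}
Up to replacing $J'$ by its inverse and tensoring each summand by a line,
$$
\BP(F,J)\iso\bigoplus_{m\ge0}\wedge^m\big(\H^1_c(X-\Sigma,E\otimes J')(\tfrac12)\big)\otimes\Wh(F).
$$
Over a finite field these lines have weight zero. The period is placed in degree zero and has dimension $2^{2n(2g-2+d)}$.
\end{Pp}

\No{5.2} A {\it polar splitting} of an extension of line bundles $0\to N\to\cG\to C\to0$ is a nowhere vanishing lift $C(-\Sigma)\to\cG$ of the inclusion into $C$. Its polar part $r$ trivializes $\HOM(C,N)(\Sigma)$ along $\Sigma$. Fix trivializations of $\Omega$ and $\cO(\Sigma)$ along $\Sigma$. When $C$ is a power of $\Omega$, we may then view $r$ as a trivialization of $N|_\Sigma$.

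For $(W,w)\in\cP_\delta$ there is a unique isotropic line subbundle $N\subset W$ such that $w$ is a polar splitting of $0\to N\to N^\perp\to\cO\to0$. This identifies $\cP_\delta$ with the stack of pairs $(N,r)$. Up to a constant on each component, $AJ$ is the multiplicative local system $\cA(N,r)$ attached to $J'^{\pm1}$. In the variable $r$ it is a Kummer sheaf, nontrivial on each of the $d$ factors.

For $1\le j\le n$ let $\cQ_j$ classify $M$, a maximal isotropic subbundle $\Lambda$, and a full flag in $\Lambda$, such that the successive quotients in $\Lambda^\perp$ are identified with
$$
\Omega^{n-1}(-\Sigma),\dots,\Omega^{n-j+1}(-\Sigma),\ N,\ \Omega^{n-j},\dots,\Omega,\ \cO,
$$
together with a polar splitting of the subquotient $(N,\Omega^{n-j})$. Here $N\in\Pic X$ varies. If $N$ is omitted, any two neighbours in this list give a class in $\H^1(X,\Omega)$. For the pair separated by $N$, we use the extension cut out by the polar splitting. Let $\ev$ be the sum of these $n-1$ classes, and put
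$$
I_j=\RG_c(\cQ_j,F\otimes\cL_\psi(\ev)\otimes\cA(N,r))\tw{\dim\cQ_j}.
$$
We have $\cQ_n=\cZ_\delta$, so $I_n$ is the period. Below the degree of $N$ is fixed.

\begin{Lm}\label{Lexch}
For $2\le j\le n$ we have $I_j\iso I_{j-1}$, with $N$ replaced by $N(-\Sigma)$, up to a line of weight zero.
\end{Lm}
\begin{proof}
Put $A=\Omega^{n-j+1}(-\Sigma)$ and $C=\Omega^{n-j}$, and consider the subquotient with graded pieces $A,N,C$. Let $\cQ'$ classify the same flags, but with a polar splitting $\xi$ of $(A,N)$ instead of a polar splitting $x$ of $(N,C)$. The subbundle $\xi(N(-\Sigma))$ has quotient $A(\Sigma)$, and $A$ is a polar splitting of this new extension. So $\cQ'\iso\cQ_{j-1}$. If $r'$ is the polar part of $\xi$, the new polar part is $-1/r'$.

Split the subquotient at the generic point. It is then given by an adelic matrix
$$
\begin{pmatrix}1&e_1&e_3\\0&1&e_2\\0&0&1\end{pmatrix},
$$
whose columns span the local lattices. The splittings become rational maps $x:C\to N$ and $\xi:N\to A$, with polar parts those of $x-e_2$ and $\xi-e_1$. The functions $\ev$ on $\cQ_j$ and $\cQ'$ differ in one term only, which is respectively
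$$
\varphi(x)=\Res\big(e_3+e_1(x-e_2)\big),\qquad\varphi'(\xi)=\Res(e_3-\xi e_2).
$$
Here $\Res$ is the sum of all residues.

Choose an effective divisor $D$ disjoint from $\Sigma$ and so large that $\H^1(\HOM(C,N)(D))=0$. Let $\cR$ classify a flag together with
\begin{itemize}
\item a splitting $x$ of $(N,C)$ with poles bounded by $\Sigma+D$, whose polar part $r$ along $\Sigma$ is invertible;
\item a splitting $\xi$ of $(A,N)$ over the finite scheme $D$.
\end{itemize}
The function
$$
\Phi=\Res\big(e_3+e_1(x-e_2)\big)+\Res_D\big((\xi-e_1)(x-e_2)\big)
$$
does not depend on the choice of the matrix. Use it in place of $\varphi$, and integrate over $\cR$ in two ways.

The function $\Phi$ is affine in $\xi$. Integration over $\xi$ forces $x$ to be regular along $D$, and gives $I_j$.

For fixed $r$, the function $\Phi$ is also affine in $x$, which runs through a torsor under $\H^0(\HOM(C,N)(D))$. By Serre duality its linear part vanishes if and only if $\xi$ extends to a global splitting with at most simple poles along $\Sigma$. The extension is unique. Call its polar part $r'$. On this locus the residue theorem for $\xi x$ gives
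$$
\Phi=\varphi'(\xi)-\Res_\Sigma(r'r).
$$
It remains to integrate over $r$ against the Kummer sheaf. The result vanishes unless $r'$ is invertible. On $\cQ'$ it is $\cA(N,-1/r')$ times a product of $d$ Gauss sums, placed in degree $d$ and of weight $d$. We get $I_{j-1}$.

The shifts and twists agree, because
$$
\dim\cR=\dim\cQ_j+2\deg D=\dim\cQ'+2\dim\H^0(\HOM(C,N)(D))+d.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Psplit}]
By Lemma~\ref{Lexch}, it suffices to compute $I_1$. Repeat the same calculation for $j=1$, with $A=\Omega^n(-\Sigma)$ and $e_1=e_3=0$. Now $\xi$ is a map $N\to\Omega^n$ without zeros on $\Sigma$. So $N=\Omega^n(-D')$ with $D'\in(X-\Sigma)^{(m)}$, and $\cA$ becomes $(J'^{\pm1})^{(m)}$.

After changing the sign of $\xi$, we are integrating $F$ against the Whittaker character over flags with quotients $\Omega^n(-D'),\Omega^{n-1},\dots,\cO$. The symmetrized $m$-fold Hecke functor at $D'=\sum m_ix_i$ is attached to the irreducible representations $\Sym^{m_i}V$. By the geometric Casselman--Shalika formula (\cite{FGV}, Theorem~4), the direct image to $(X-\Sigma)^{(m)}$ is therefore $E^{(m)}\tw m\otimes\Wh(F)$.

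Finally, $\RG_c(X-\Sigma,E\otimes J'^{\pm1})$ is placed in degree one. It has dimension $2n(2g-2+d)$, since $J'$ is tame. The cohomology of the $m$-th symmetric power is its $m$-th exterior power.
\end{proof}

\Sect{6. Proofs of the theorems}

\No{6.1} Let $Y$ be smooth and connected. Consider the assertion

\smallskip
\centerline{$(*)$\quad $\BP(F,J)$ is placed in degree zero and has dimension $2^{2n(2g-2+d)}$.}

\begin{Lm}\label{Lbig}
The assertion $(*)$ holds if $d\ge2$ and $J$ has finite order prime to $p$.
\end{Lm}
\begin{proof}
The pairs $(\cC,\div\delta)$ are parametrized by the pull-back to $X^{(2d)}$ of the squaring map of Picard varieties. This variety is smooth. It is connected, because $\pi_1(X^{(2d)})$ maps onto the fundamental group of the Picard variety. So there is a family over a smooth connected curve $S$ that contains $Y$, whose fibre at some point $s$ is the covering of 5.1, and whose other fibres are smooth. After a finite base change, $J$ spreads out over $S-s$.

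Since $d\ge2$, no node separates $Y_s$. So the $d$ vanishing cycles are nonzero in $\H_1(Y,\ZZ_\ell)$, and $\sigma$ acts on them by $-1$. Choose $\chi$ of $\ell$-power order such that $J_\chi$ is nontrivial on each of them. By Proposition~\ref{Pclean} the periods for $J_\chi$ have no vanishing cycles at any point of $S$. By Proposition~\ref{Psplit}, $(*)$ holds for $J_\chi$. By Proposition~\ref{Pconst} it holds for $J$.
\end{proof}

\No{6.2} Coverings with fewer than four branch points cannot be degenerated in this way. We reach them from coverings with more branch points.

\begin{Lm}\label{Lsmall}
The assertion $(*)$ holds for all $d\geq 0$ if $J$ has finite order prime to $p$.
\end{Lm}
\begin{proof}
Assume $(*)$ for $d+1$, and put $P=\BP(F,J)$. Pick $x\in X$ with $\delta(x)\ne0$. Let $\delta_s$ be $\delta$ viewed as a section of $\cC(x)^2$. Then $Y_s$ has one node, and its normalization is $Y$. Include $\delta_s$ in a family as in 4.1. Gluing the two fibres of $J$ over $x$, we get a local system on $Y_s$ of finite order prime to $p$, and it deforms with the curve.

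\Step1 View $\bar\cZ_s$ as the locus where $s_i$ has a pole of order at most $i$ at $x$, inside the version of $\bar\cZ_\delta$ with poles at $x$. Measure the $D_i$ with respect to $\delta$. The relevant strata of $\bar\cZ_s$ are $\cZ^0=\cZ_\delta,\cZ^1,\dots,\cZ^n=\cZ_s$, where $\cZ^j$ is given by
$$
D_1=\dots=D_j=-x,\qquad D_{j+1}=\dots=D_n=0.
$$
Let $\IC_j$ be the intermediate extension of $\cL_\psi(\ev)\otimes AJ\tw{\dim\cZ^j}$ from $\cZ^j$.

The Abel--Jacobi maps of large degree are smooth with connected fibres. So the cohomology sheaves of an equivariant complex on $\cZ^j$ are multiples of $\cL_\psi(\ev)\otimes AJ$. The correspondences defining equivariance have connected fibres, so they preserve the socle filtration. Hence $\Psi_J$ is a successive extension of the $\IC_j$.

\Step2 Let $V_j\subset\wedge^jV$ be the $j$-th fundamental representation, and $K_j$ the corresponding Hecke transform of $\cW\otimes AJ$ at $x$. It is equivariant, and it is a summand of $\He_x^j(\cW\otimes AJ)$. The complex $\He_1\cdots\He_j(\cW\otimes AJ)$ is locally acyclic over $X^j$. Its fibres at distinct points are perverse, by the calculation of Proposition~\ref{PHecke}. So all its fibres are perverse. Thus $K_j$ is perverse, and it is semisimple by the decomposition theorem \cite{BBD}.

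For the modifications involved we have $tM\subset M'$, and $M/(M\cap M')$ has length at most $j$. So $s_i$ acquires a pole of order at most $\min(i,j)$. Hence $K_j$ is supported on $\bar\cZ_s$ and vanishes on $\cZ^i$ for $i>j$. Over a point of $\cZ^j$ there is exactly one $M$, namely $(M'+t^{-1}\bar L_j)^\vee+t^{-1}\bar L_j$, and it lies in the open Schubert cell. Therefore $K_j$ is the sum of $\IC_j$ and copies of $\IC_i$ with $i<j$.

We have $\RG_c(F\otimes K_j)\cong V_j\otimes P$. By induction on $j$, the graded space $\RG_c(F\otimes\IC_j)$ is isomorphic to a sum of copies of $P$. By Step~1 and Proposition~\ref{Pnear}, $\BP_{\bar\eta}$ is a successive extension of copies of $P$. The highest and the lowest cohomology of $P$ both survive in such an extension. Since $\BP_{\bar\eta}$ is nonzero and placed in degree zero, the same is true of $P$.

\Step3 Let $h_j$ be the Euler characteristic of
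$$
\RG_c(\cZ^j,F\otimes\cL_\psi(\ev)\otimes AJ)\tw{\dim\cZ^j}.
$$
Stratifying the support of $K_j$, we get
$$
\dim V_j\cdot h_0=h_j+\sum_{i<j}m_{ij}h_i.
$$
Up to sign, $m_{ij}$ is the Euler characteristic of a stalk of $K_j$ on $\cZ^i$. It is computed on the affine Grassmannian at $x$, where $\delta$ is the square of a unit. So it depends neither on $Y$ nor on $J$. Thus $h_n=\kappa h_0$ with $\kappa$ independent of $Y$ and $J$.

The node of $Y_s$ does not separate. So there is a character $\chi$ on $Y_{\bar\eta}$ of $\ell$-power order such that $J_\chi$ is ramified at the node. This twist is trivial modulo $\ell$, so it changes the Euler characteristic of neither $\BP_s$ nor $\BP_{\bar\eta}$. By Proposition~\ref{Pclean}, $h_n=2^{2n(2g-1+d)}$.

The whole argument also applies to $d=2$, where $h_0$ is known by Lemma~\ref{Lbig}. Hence $\kappa=2^{2n}$, and $h_0=2^{2n(2g-2+d)}$. Apply this to $d=1$ and then to $d=0$.
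\end{proof}

\No{6.3} {\it Proof of Theorem~\ref{T1}.}
The pro-$\ell$ part of $J$ is inverted by $\sigma$. If $\chi$ is a square root of it, then $J_{\chi^{-1}}$ has finite order. By Proposition~\ref{Pconst}, it suffices to prove $(*)$ for characters of finite order. In case b) this is Lemma~\ref{Lsmall}.

In case a) write the character as $J_\chi$, where $J$ has order prime to $p$ and $\chi$ has $p$-power order. The complex $\cB_J\otimes A\chi$ comes from a finite field. By the generic vanishing theorem of \cite{EK}, after a general twist by a character of $\H_1(Y,\ZZ_\ell)$, each of its perverse cohomology sheaves has cohomology in degree zero only. By Proposition~\ref{Pconst}, $\dim\H^i\BP(F,J_\chi)$ is therefore the Euler characteristic of ${}^p\cH^i(\cB_J)\otimes A\chi$. Since $\Jac Y$ is proper, this number does not depend on $\chi$ \cite{I}. So $(*)$ follows from the case $\chi=1$.

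In particular, $\BP(F,\Qlb)\ne0$. By Proposition~\ref{PCliff}, a nonzero multiple of $\gamma$ extends to a homomorphism $\Cl(\HH_J)\to\End\BP(F,J)$. The source is a matrix algebra, and by $(*)$ the two sides have the same dimension. So it is an isomorphism. The right-hand side of (\ref{square}) is $\wedge^\bullet\HH_J$, which is identified with $\Cl(\HH_J)$ by antisymmetrization. \qed

\No{6.4} {\it Proof of Theorem~\ref{T2}.}
Twist $F$ so that $\Wh(F)$ has weight zero, that is, $|\on{W}(f)|=1$. The geometrically irreducible summands of $E$ are pairwise nonisomorphic and symplectic. So $E$ is pure of weight zero by \cite{Laf}, and so is $\HH_J$. The map $\gamma$ is Frobenius equivariant. By Theorem~\ref{T1}, $P=\BP(F,J)$ is pure of some weight $\omega$, and
$$
q^{-\omega}|\tr(\Fr,P)|^2=\tr(\Fr,P\otimes P^*)=\det(1+\Fr,\HH_J).
$$
By the trace formula, $\tr(\Fr,P)=\pm\on{B}(f,J)$. It remains to show that $\omega=0$. We follow the proof of $(*)$, extending the finite field when needed.

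The weight $\omega$ does not change under $J\mapsto J_\chi$ with $\chi$ of finite order. Indeed, let $K$ be a pure perverse sheaf of weight $e$ on $\Jac Y$. By the hard Lefschetz theorem, the Betti numbers of $K\otimes A\chi$ are symmetric about zero. So the alternating sum of all the weights in its cohomology is $e$ times the Euler characteristic of $K$, independently of $\chi$. Apply this to the constituents of $\cB_J$.

In Lemma~\ref{Lbig} the periods form a local system on $S$, whose determinant has constant weight. At the split fibre the weight is zero by Proposition~\ref{Psplit}, since $\H^1_c=\H^1$ there. So $\omega=0$ for $d\ge2$.

In Lemma~\ref{Lsmall}, the space $\RG_c(F\otimes\IC_j)$ is a subquotient of $\RG_c(F\otimes K_j)$, so it is pure of weight $\omega$. By Gabber's theorem (\cite{BB}, Sect.~5.1), the pieces of $\Psi_J$ of weights $e$ and $-e$ are geometrically isomorphic. Hence the average weight of $\BP_{\bar\eta}$ is $\omega$. This average is zero by the case $d+1$. \qed

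\end{document}
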